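\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{Conjecture}{Conjecture}
\newtheorem{Corollary}[Conjecture]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
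\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fI}{\mathfrak{I}}

\title{Linear groups over profinite rings are zero-dimensional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a closed group of automorphisms of a spherically homogeneous rooted tree which is linear over a commutative profinite ring has Hausdorff dimension zero. This proves a conjecture of Abért and Virág, with no assumption on zero-divisors, transitivity or the degrees of the tree. The main step is that a non-abelian free pro-$p$ group is not linear over any commutative profinite ring, which answers Problem 14.42 of the Kourovka Notebook.
\end{abstract}

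\maketitle

\section{introduction}

Let $T$ be a spherically homogeneous rooted tree. The level stabilizers $\St(n)$ define a metric on $\Aut T$, in which the cosets of $\St(n)$ have diameter $|\Aut T:\St(n)|^{-1}$. The \textit{density sequence} of a closed subgroup $G\le_c\Aut T$ is
$$\gamma_n(G):=\frac{\log|G:\St_G(n)|}{\log|\Aut T:\St(n)|}\qquad(n\ge1).$$
By \cite[Theorem 2.4]{BS}, the Hausdorff dimension of $G$ equals $\liminf\gamma_n(G)$. If $\gamma_n(G)\to0$, then $G$ is said to have \textit{strong zero Hausdorff dimension}.

Let $W_p$ be the \textit{group of $p$-adic automorphisms}, i.e. a Sylow pro-$p$ subgroup of the automorphism group of the $p$-adic tree. Every countably based pro-$p$ group embeds in $W_p$. Abért and Virág predicted that the linear ones can only do so with small image \cite[Conjecture 8.4]{AV}:

\begin{Conjecture}[Abért and Virág]\label{conj}
A closed subgroup of $W_p$ which is linear over a commutative pro-$p$ ring has Hausdorff dimension zero.
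\end{Conjecture}

The closest earlier work is that of Fariña-Asategui, who states this conclusion for linear groups over integral domains acting on bounded trees \cite[Theorem 1]{FA}. The proof given there treats level-transitive groups. It rests on the assertion that the projections of such a group to deep subtrees are weakly branch whenever its dimension is positive \cite[Theorem 2.1]{FA}. That assertion is false: in Proposition \ref{prop:free} we construct a level-transitive free pro-$p$ subgroup of $W_p$ of positive dimension which acts freely on the boundary. We therefore use no result of \cite{FA}. Our main theorem is the following:

\begin{Theorem}\label{thm:A}
Let $R$ be a residually finite commutative ring, for instance any commutative profinite ring, and let $T$ be any spherically homogeneous rooted tree. If $G\le_c\Aut T$ is isomorphic as an abstract group to a subgroup of $\GL_d(R)$, then $G$ has strong zero Hausdorff dimension. If moreover every vertex of $T$ has at most $M$ immediate descendants, then
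$$\sum_{n\ge1}\gamma_n(G)\le C(d,M),$$
where the constant depends only on $d$ and $M$.
\end{Theorem}

This contains Conjecture \ref{conj}. It also covers continuous representations over non-archimedean local fields, as compact groups preserve lattices. Summability cannot be replaced by a faster rate of decay; see Remark \ref{rem:sharp}.

The proof has two independent steps. A \textit{pro-$p$ identity} of a pro-$p$ group $P$ is a non-trivial element $w$ of a free pro-$p$ group $F$ of finite rank which is killed by every continuous homomorphism $F\to P$. Its \textit{degree} is the largest $m$ such that $w-1$ lies in the $m$th power of the augmentation ideal of $\Fp[[F]]$. The first step shows that identities force small dimension:

\begin{Theorem}\label{thm:B}
Let $P\le_c\Aut T$ be a pro-$p$ group with a pro-$p$ identity of degree~$m$, and let $N_n$ be the number of vertices at level $n$. Then
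$$\sum_{n\ge0}\frac{\log_p|\St_P(n):\St_P(n+1)|}{N_{n+1}}\le\frac{m-1}{p-1}.$$
\end{Theorem}

Equality holds for the $p$-adic adding machine, with $m=2$. Summability was proved for solvable subgroups of $W_p$ in \cite[Theorem 6]{AV}. The second step provides the identities:

\begin{Theorem}\label{thm:C}
For every prime $p$ and every $d\ge1$ there is a pro-$p$ identity in two variables satisfied by every pro-$p$ group which embeds abstractly in $\GL_d(R)$ for some residually finite commutative ring $R$. In particular, a non-abelian free pro-$p$ group is not linear over any commutative profinite ring.
\end{Theorem}

By Proposition \ref{prop:free}, no proof of Conjecture \ref{conj} can avoid this non-linearity problem. It goes back to Lubotzky and Shalev \cite{LS} and appears as \cite[Problem 14.42]{Kou}. It was solved by Zubkov for $d=2$ and $p$ odd \cite{Zub}, by Ben-Ezra and Zelmanov for $d=2$ and rings of characteristic $2$ \cite{BZ}, and by Barnea and Larsen for local fields \cite{BL}. Zelmanov announced a solution for $p$ large with respect to $d$ \cite{Zel}. To our knowledge the remaining cases were open.

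Our proof borrows several ideas. Successive approximation and Noetherian arguments over trace rings appear in \cite{Zub,BZ}. The use of the adjoint representation and its trace ring follows Pink \cite{Pink}, and Lemma \ref{lem:conductor} is a form of Razmyslov's trace absorption argument. We apply these tools to a minimal counterexample, and show that it would contain an element whose centralizer is too large for a free pro-$p$ group.

We also obtain the following versions of \cite[Corollaries 2 and 3]{FA}, valid on all spherically homogeneous trees. Part (i) was proposed in \cite{AV}.

\begin{Corollary}\label{cor}
Let $G\le_c\Aut T$.
\begin{enumerate}[\normalfont(i)]
\item If $G$ satisfies a law, then it has strong zero Hausdorff dimension.
\item If $G$ is just-infinite of positive Hausdorff dimension, then its continuous linear representations over commutative profinite rings have finite image.
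\end{enumerate}
\end{Corollary}

Two limitations should be stated. The constant $C(d,M)$ is not effective. Moreover, we do not treat discontinuous representations over rings such as $\mathbb{C}$, which the statement in \cite{FA} includes. We show in Remark \ref{rem:abstract} that Conjecture \ref{conj} for arbitrary commutative rings is equivalent to a negative answer to \cite[Problem 14.40]{Kou}, which we leave open.

\subsection*{\textit{\textmd{Organization}}} Section \ref{sec:id} contains the proof of Theorem \ref{thm:B}, its consequences, and the example mentioned above. In Section \ref{sec:lin} we study representations of free pro-$p$ groups, and we end by deducing Theorems \ref{thm:C} and \ref{thm:A}.

\subsection*{\textit{\textmd{Notation}}} The $n$th level of $T$ is $\mathcal{L}_n$. It has $N_n$ vertices, each with $m_n\ge2$ immediate descendants. Groups act on the left. Rings have an identity, and a ring is residually finite if its ideals of finite index intersect trivially. Simple algebraic groups are connected and may have a finite center.

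\section{Groups satisfying a pro-$p$ identity}\label{sec:id}

In this section we first bound the layers of a transitive action by differentiating an identity. Averaging over the orbits then gives Theorem \ref{thm:B}. We finish with some applications and examples.

\subsection{Transitive actions}

Let $F$ be free pro-$p$ on $x_1,\dotsc,x_r$. Then $\Fp[[F]]$ is the algebra of non-commutative power series in the $x_i-1$. The \textit{order} of a non-zero series is the least degree of its terms. A series $D$ of order $0$ is a unit. One of order $m\ge1$ can be written as
$$D=\sum_iD_i(x_i-1),$$
where some Fox derivative $D_i$ has order $m-1$. We say that $D$ \textit{vanishes on} a finite $\Fp[[P]]$-module $X$ if $\phi(D)X=0$ for every continuous homomorphism $\phi:F\to P$.

Let $P$ be a pro-$p$ group with an identity $w\in F$ of degree $m$. Let
$$P=H_0>H_1>\dotsb>H_\ell$$
be open subgroups, each of index $p$ in the previous one, and let $K_j$ be the core of $H_j$ in $P$. Following Kaloujnine, we choose coordinates $t_0,\dotsc,t_{\ell-1}\in\Fp$ on $P/H_\ell$ such that $t_0,\dotsc,t_{j-1}$ are coordinates on $P/H_j$ and
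$$gt_j-t_j\in U_j\qquad(g\in P).$$
Here $U_j$ is the $P$-module of $\Fp$-valued functions on $P/H_j$. It has as a basis the monomials in $t_0,\dotsc,t_{j-1}$ with all exponents less than $p$. By transitivity, every non-zero submodule of $U_j$ contains the constants.

The map $z\mapsto zt_j-t_j$ identifies $K_j/K_{j+1}$ with a submodule $V_j\le U_j$. Let $o_j$ be the least order of a non-zero series vanishing on $V_j$. Such a series exists, as $w-1$ vanishes on every module. Note that $o_j=0$ if and only if $V_j=0$.

\begin{lemma}\label{lem:fox}
Let $X\le U_{j+1}$ be a submodule not contained in $U_j$. A non-zero series $D$ vanishing on $X$ has order at least $o_j+1$.
\end{lemma}
\begin{proof}
The subspaces $E_k:=\bigoplus_{i\le k}U_jt_j^i$, for $0\le k<p$, are submodules. Setting $E_{-1}:=0$, we have $E_k/E_{k-1}\cong U_j$. Let $k\ge1$ be minimal with $X\le E_k$. The image of $X$ in $E_k/E_{k-1}$ contains the constants, so there is $y\in X$ with $y\equiv t_j^k$ modulo $E_{k-1}$.

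For $g\in P$, let $c(g)\in U_j$ be the image of $gy-y$ in $E_{k-1}/E_{k-2}$. Then
$$c(gz)=c(g)+k\cdot g(zt_j-t_j)\qquad(z\in K_j).$$
As $X\ne0$, the series $D$ is not a unit, and $\phi(D)y=0$ gives
$$\sum_i\phi(D_i)\,c(\phi(x_i))=0\quad\text{in }U_j$$
for every $\phi$. Replace one value $\phi(x_i)$ by $\phi(x_i)z$, with $z\in K_j$. This does not change the action of $F$ on $U_j$. Subtracting the two equations yields $\phi(D_i)\phi(x_i)(zt_j-t_j)=0$. Since $\phi(x_i)V_j=V_j$, every $D_i$ vanishes on $V_j$.
\end{proof}

\begin{proposition}\label{prop:trans}
We have $\sum_{j<\ell}p^{-j-1}\dim V_j\le(m-1)/(p-1)$.
\end{proposition}
\begin{proof}
Lemma \ref{lem:fox}, with $X=U_{j+1}$ and $D=w-1$, gives $o_j\le m-1$.

Order the monomials lexicographically, later variables being more significant. Then $\dim V_k$ is the number of leading monomials of elements of $V_k$. Let $j<k$. Ordering the monomials $\mu$ in $t_{j+1},\dotsc,t_{k-1}$ gives a filtration of $U_k=\bigoplus_\mu\mu U_{j+1}$ by submodules, with all factors isomorphic to $U_{j+1}$. The induced factors of $V_k$ are submodules $X_\mu\le U_{j+1}$, and a series vanishing on $V_k$ vanishes on each of them. If a leading monomial of $V_k$ involves $t_j$, then some $X_\mu$ is not contained in $U_j$, and so $o_k>o_j$ by Lemma \ref{lem:fox}.

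Now fix $1\le o\le m-1$, and let $j_1<j_2<\dotsb$ be the indices $j$ with $o_j=o$. No leading monomial of $V_{j_i}$ involves any of $t_{j_1},\dotsc,t_{j_{i-1}}$. Hence $\dim V_{j_i}\le p^{j_i-i+1}$, and these indices contribute at most $\sum_{i\ge1}p^{-i}=1/(p-1)$ to the sum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For $v\in\mathcal{L}_{n+1}$ with $P$-orbit $O$, let $p^{\theta(v)|O|}$ be the order of the group induced by $\St_P(n)$ on $O$. Then
$$\log_p|\St_P(n):\St_P(n+1)|\le\sum_{v\in\mathcal{L}_{n+1}}\theta(v).$$
Let $v_0,\dotsc,v_k$ be a path from the root. Refine the chain of stabilizers of these vertices to a chain $(H_j)$ as above. If $v_n$ and $v_{n+1}$ have stabilizers $H_a$ and $H_b$, then $\St_P(n)\le K_a$ and the orbit of $v_{n+1}$ has size $p^b$. Thus
$$\theta(v_{n+1})\le p^{-b}\log_p|K_a:K_b|\le\sum_{a\le j<b}p^{-j-1}\dim V_j.$$
By Proposition \ref{prop:trans}, we get $\theta(v_1)+\dotsb+\theta(v_k)\le(m-1)/(p-1)$. Average over $v_k\in\mathcal{L}_k$ and let $k\to\infty$.
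\end{proof}

\subsection{Some applications}

We next pass from pro-$p$ groups to arbitrary closed subgroups.

\begin{corollary}\label{cor:sylow}
Let $G\le_c\Aut T$, and assume that for every prime $p$ the Sylow pro-$p$ subgroups of $G$ satisfy a pro-$p$ identity $w_p$. Then $\gamma_n(G)\to0$. If $m_n\le M$ for all $n$, then $\sum_n\gamma_n(G)$ is bounded in terms of $M$ and the degrees of the $w_p$ with $p\le M$.
\end{corollary}
\begin{proof}
Put $a_n:=\log|\St_G(n):\St_G(n+1)|$ and
$$b_n:=\log|\St(n):\St(n+1)|=N_n\log(m_n!)\ge\tfrac12N_{n+1}\log m_n.$$
If $m_n\le M$, only primes $p\le M$ divide $|\St_G(n):\St_G(n+1)|$. Its $p$-part is the corresponding index for a Sylow pro-$p$ subgroup. Theorem \ref{thm:B} therefore gives
\begin{equation}\label{eq:sum}
\sum_{n:\,m_n\le M}\frac{a_n}{N_{n+1}}\le\sum_{p\le M}\frac{(\deg w_p-1)\log p}{p-1}.
\end{equation}
As $N_{n+1}\ge2N_n$, we also have $\sum_n\gamma_n(G)\le\frac4{\log2}\sum_na_n/N_{n+1}$. This proves the second statement.

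Some finite $2$-group does not satisfy $w_2$. Hence there is $k\ge4$ such that no $G/\St_G(n)$ has an alternating composition factor of degree greater than $k$. A permutation group of degree $N$ with this property has order at most $k!^{(N-1)/(k-1)}$ by \cite[Corollary 1.5]{Mar}. So $a_n\le cN_{n+1}$ for a constant $c$. Together with \eqref{eq:sum}, this gives $\limsup a_n/b_n\le2c/\log M$ for every $M\ge2$. Thus $a_n/b_n\to0$, and so $\gamma_n(G)\to0$.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $\epsilon_n\ge0$ with $\sum_n\epsilon_n\le1$. In the $p$-adic tree, choose pairwise incomparable vertices, $\lfloor\epsilon_np^n\rfloor$ of them at level $n$. The $p$-cycles at these vertices topologically generate an elementary abelian group $G\le_cW_p$ with $\log_p|\St_G(n):\St_G(n+1)|=\lfloor\epsilon_np^n\rfloor$. This group embeds in $\GL_2(\Fp[[t]])$. So summability is the best possible decay in Theorem \ref{thm:A}.
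\end{remark}

The next example shows that positive dimension does not produce rigid stabilizers.

\begin{proposition}\label{prop:free}
The free pro-$p$ group $F$ of countably infinite rank is isomorphic to a level-transitive closed subgroup of $W_p$ which acts freely on the boundary of the tree and has Hausdorff dimension at least $1/(p+1)$ in $W_p$.
\end{proposition}
\begin{proof}
Fix a basis of $F$ converging to $1$, and a base $R_1\ge R_2\ge\dotsb$ of open normal subgroups. We construct compatible continuous homomorphisms $\phi_n:F\to W_p/\St_{W_p}(n)$ which are transitive on $\mathcal{L}_n$. Let $H_n$ be the stabilizer in $F$ of the leftmost vertex of $\mathcal{L}_n$.

Let $n$ be even. All but finitely many basis elements lie in $\ker\phi_n$. Send $p^n$ of them to generators of $\St_{W_p}(n)/\St_{W_p}(n+1)$ and the rest of them to $1$. Lift the images of the other basis elements arbitrarily. This defines $\phi_{n+1}$.

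Let $n$ be odd, and let $k$ be minimal with $H_n\not\le R_k$. Choose a maximal subgroup $H_{n+1}$ of $H_n$ containing $H_n\cap R_k$. It is normal of index $p$ in $H_n$, so the action on $F/H_{n+1}$ defines a lift $\phi_{n+1}$ of $\phi_n$.

The odd steps ensure that $\bigcap_nH_n=1$. Hence the limit action is faithful and regular on the boundary. The even steps give $\log_p|\phi_n(F)|\ge\sum_{j<n,\ j\text{ even}}p^j$, which is at least $\frac1{p+1}\log_p|W_p:\St_{W_p}(n)|$.
\end{proof}

Every projection of this group to a subtree acts freely on the boundary of that subtree, so none of them is weakly branch. This contradicts \cite[Theorem 2.1]{FA}. The proof of inequality (2.4) there requires an injective projection to remain injective on the congruence quotients, and this need not happen.

\begin{remark}\label{rem:abstract}
Problem 14.40 of \cite{Kou} asks whether a non-abelian free pro-$p$ group is linear, as an abstract group, over some commutative ring. If it is, then so is the one of countable rank, and Proposition \ref{prop:free} gives a linear closed subgroup of $W_p$ of positive dimension. Conversely, let $G\le_cW_p$ have positive dimension and be linear over $R$. By Theorem \ref{thm:B} it has no pro-$p$ identity. So the free pro-$p$ group of rank $2$ embeds in a Cartesian power of $G$, which is linear over a Cartesian power of $R$.
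\end{remark}

\section{Linear representations of free pro-$p$ groups}\label{sec:lin}

In this section $p$ is a fixed prime and $F$ denotes a non-abelian free pro-$p$ group of finite rank. We use the following known results.
\begin{enumerate}[\normalfont(F1)]
\item The group $F$ is torsion-free and projective, its closed subgroups are free pro-$p$, and the centralizer of a non-trivial element is isomorphic to $\Zp$; see \cite{RZ}. It follows that $F$ has no non-trivial solvable normal subgroup, and that finitely many non-trivial normal subgroups intersect non-trivially.
\item (Serre \cite[Theorem 1.17]{DDMS}) Finite index subgroups of a finitely generated pro-$p$ group are open. Hence its homomorphisms to profinite groups are continuous.
\item (Barnea and Larsen \cite{BL}) The group $F$ has no faithful continuous linear representation over a local field.
\item (Shirshov \cite[\S4.2]{Row}) Let $C$ be a subring of a field $K$, and let $S\subseteq\mathrm{M}_n(K)$ be finite. If the words of length at most $2n$ in $S$ are integral over $C$, then $C[S]$ is a finitely generated $C$-module.
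\item (\cite{Hiss}, \cite[Proposition 1.11]{Pink}) The adjoint module of a simple simply connected algebraic group has a unique non-trivial composition factor, except in the \textit{special cases}: types $B_n$, $C_n$ ($n\ge2$) and $F_4$ in characteristic $2$, and $G_2$ in characteristic $3$. In these cases there are two such factors $V_s$ and $V_l$, whose non-zero weights are the short roots and the long roots respectively. The submodule generated by the short root spaces then has no long root as a weight.
\end{enumerate}

\subsection{Bounded representations}

Call a ring $A$ \textit{admissible} if it is a normal complete Noetherian local domain with finite residue field of characteristic $p$. We write $\fm$ for its maximal ideal, $K$ for its field of fractions, and $\bar A$ for its integral closure in an algebraic closure $\bar K$. The integral closure of $A$ in a finite extension of $K$ is finite over $A$, and is admissible of the same Krull dimension. Passing to it will be called \textit{enlarging $K$}. Finitely generated $A$-modules carry their profinite $\fm$-adic topology.

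A representation $\rho:F\to\GL_d(K)$ is \textit{bounded} if its matrix entries lie in a finitely generated $A$-module. It is then continuous by (F2), it preserves an $A$-lattice in $K^d$, and its eigenvalues lie in $\bar A$. Regular functions on the Zariski closure of $\rho(F)$ are also bounded and continuous on $F$. In particular, rational representations of this closure are bounded on $F$, after enlarging $K$.

We call a bounded $\rho$ \textit{tight} if no non-maximal prime $\mathfrak{P}$ of $\bar A$ contains both $p$ and all the elements $\mu-1$, where $\mu$ runs over the eigenvalues of all $\rho(h)$. Our goal is:

\begin{theorem}\label{thm:bounded}
No bounded representation of $F$ is faithful.
\end{theorem}

\begin{lemma}\label{lem:tight}
Let $\rho:F\to\GL_d(K)$ be bounded.
\begin{enumerate}[\normalfont(i)]
\item Tightness is unaffected by enlarging $K$ or restricting to an open subgroup.
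\item If $\rho(F)$ lies in a simple algebraic group $\bG$, then $F$ is tight either on all the non-trivial rational $\bG$-modules or on none of them.
\item If $\rho$ is tight and $k\ge1$, then $A$ is finite over the closed subring $B_0$ generated by the coefficients of the polynomials $\det(t-\rho(h))^k$, $h\in F$. Moreover, every ring between $B_0$ and $A$ is complete, Noetherian and local.
\end{enumerate}
\end{lemma}
\begin{proof}
As $h^{p^j}\to1$, every eigenvalue $\mu$ is congruent to $1$ modulo the maximal ideal of $\bar A$. So if $p\in\mathfrak{P}$ and $\mu^i\equiv1\pmod{\mathfrak{P}}$ for some $i\ge1$, then $\mu\equiv1\pmod{\mathfrak{P}}$. This proves (i). It also proves (ii), since the weights of a non-trivial module span a subgroup of finite index in the character lattice.

For (iii), tightness says that $p$ and the coefficients of the polynomials $\det(t-\rho(h))^k-(t-1)^{dk}$ generate an $\fm$-primary ideal. Finitely many coefficients $c_1,\dotsc,c_r$ suffice. By the complete Nakayama lemma, $A$ is finite over the image of $\Zp[[t_1,\dotsc,t_r]]$ under $t_i\mapsto c_i$. Both assertions follow.
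\end{proof}

\subsection{A minimal counterexample}

From now until the end of its proof, we assume that Theorem \ref{thm:bounded} is false. A \textit{counterexample} is a faithful bounded representation, for any $F$ and any $A$.

\begin{proposition}\label{prop:min}
There is a tight counterexample $F\le\GL_d(K)$ with the following properties, which persist when $K$ is enlarged.
\begin{enumerate}[\normalfont(i)]
\item The Zariski closure $\bG$ of $F$ is simple and simply connected.
\item The Krull dimension of $A$ is at least $2$.
\item If $X\subseteq K^d$ is an $F$-invariant reflexive lattice and $0\ne b\in A$, then $F\cap(1+b\End_A(X))\ne1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Delta$ be the least dimension of the Zariski closure of a counterexample. Take a counterexample $\rho$ whose closure $\bH$ has dimension $\Delta$. Passing to an open subgroup of $F$, we may assume that $\bH$ is connected. The map from $\bH$ to the product of its adjoint simple quotients has solvable kernel. By (F1), one of these quotients is faithful on $F$. By minimality it has dimension $\Delta$, so $\bH$ is simple.

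\textit{There is a tight counterexample with closure of dimension $\Delta$.} Replace $\rho$ by a non-trivial irreducible $\bH$-module, of dimension $n$ say. It is still faithful, as $F$ is torsion-free, and $\rho(F)$ now spans $\mathrm{M}_n(K)$. Let $S$ be the image of a basis of $F$. Let $A_1\subseteq A$ be the closed subring generated by the coefficients of the characteristic polynomials of the words of length at most $2n$ in $S$. It is a quotient of a power series ring over $\Zp$ in finitely many variables.

By (F4), the ring $A_1[S]$ is a finite $A_1$-module. It is therefore compact and contains $\rho(F)$. Its span over the fraction field of $A_1$ is a finite-dimensional simple algebra. Split this algebra over a finite extension $K'\subseteq\bar K$ of its center. We obtain a representation $F\to\GL_n(K')$ which is conjugate to $\rho$ over $\bar K$, and is bounded over the integral closure of $A_1$ in $K'$. It is tight by the definition of $A_1$.

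Among the tight counterexamples with closure of dimension $\Delta$, we now choose $\rho$ with $A$ of least Krull dimension. Property (ii) holds by (F3). By Lemma \ref{lem:tight} and the first paragraph, we may assume that the closure $\bH$ is simple.

\textit{Proof of \textnormal{(i)}.} Let $\bG\to\bH$ be the simply connected cover, with $\bG$ embedded as a matrix group. Enlarge $K$ and lift a basis of $F$ to $\bG(K)$. Let $\Gamma$ be the abstract group generated by the lifts. A matrix entry $f$ of $\bG$ satisfies a monic equation over $K[\bH]$, whose coefficients are bounded on $\rho(F)$. As $A$ is normal, we get $bf(\Gamma)\subseteq A$ for some $b\ne0$. So the closure of $\Gamma$ is a bounded profinite subgroup of $\bG(K)$, and it maps continuously onto $\rho(F)$. By projectivity, $\rho$ lifts to a bounded representation into $\bG(K)$. The lift is faithful and Zariski-dense, and it is tight by Lemma \ref{lem:tight}(ii).

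\textit{Proof of \textnormal{(iii)}.} Let $\fp$ be a prime of height one, so that $A_\fp$ is a discrete valuation ring. The representation on $X_\fp/\fp X_\fp$ is bounded and tight over the normalization of $A/\fp$. Its Zariski closure has dimension at most $\Delta$. Indeed, any $\Delta+1$ matrix entries in a basis of $X_\fp$ satisfy a non-zero polynomial relation on $F$, which can be scaled to remain non-zero modulo $\fp$. As $\dim A/\fp<\dim A$, minimality shows that this representation has a non-trivial kernel.

The $j$th derived subgroup of this kernel is non-trivial by (F1), and it lies in $1+\fp^{2^j}\End(X_\fp)$. Take $j$ large and intersect these subgroups over the finitely many $\fp$ containing $b$. Since $X=\bigcap_\fp X_\fp$, we obtain (iii). The same argument applies after enlarging $K$.
\end{proof}

We fix such a counterexample, and we let $W$ and $\Phi$ be the Weyl group and the root system of $\bG$. Call $h\in F$ \textit{generic} if it is regular semisimple and no non-trivial character of its maximal torus vanishes on it, i.e. $\chi(h)\ne1$ for all $\chi\ne0$.

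The generic elements are dense in $F$. Indeed, for each $\chi\ne0$, the product $\prod_{w\in W}(1-w\chi)$ extends to a non-zero regular class function on $\bG$. Its zero set in $F$ is closed. It has empty interior, because cosets of open subgroups are Zariski-dense. Baire's theorem now applies.

Fix a generic $g\in F$. Enlarge $K$ so that its maximal torus splits and a composition series of $\fg:=\mathrm{Lie}(\bG)\subseteq\mathrm{M}_d(K)$ is defined over $K$. Write
$$\fg=\ft\oplus\fr,\qquad\fr=\bigoplus_{\alpha\in\Phi}Ky_\alpha,$$
for the root space decomposition with respect to this torus. Choose an $F$-invariant reflexive lattice $X$, for instance the double dual of any invariant lattice, and put
$$\cO:=\End_A(X),\qquad F(b):=F\cap(1+b\cO).$$

The algebra $\Omega:=\Zp[[F]]$ acts on every rational $\bG$-module over $K$. It acts on $\mathrm{M}_d(K)$ by conjugation, preserving $\cO$ and $\fg$. We write $[h]$ for $h\in F$ regarded as an element of $\Omega$, and set $\delta:=[g]-1$. On each module $\delta$ is diagonalizable. Let $e$ be the projection onto $\operatorname{im}\delta$ along $\ker\delta$. Let $\delta^+$ be the inverse of $\delta$ on $\operatorname{im}\delta$, extended by zero on $\ker\delta$. On $\fg$, the map $e$ is the projection onto $\fr$ along $\ft$.

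Let $\fI\subseteq K[\bG]$ be the ideal of the identity. A function $f\in\fI^j$ is a polynomial in the entries of $u-1$ with no terms of degree less than $j$. So there is $0\ne c_f\in A$ with
\begin{equation}\label{eq:taylor}
c_ff(u)\in b^jA\qquad\text{for all }0\ne b\in A\text{ and }u\in F(b).
\end{equation}
We say that a statement holds for \textit{sufficiently divisible} elements if it holds for those lying in some non-zero ideal of $A$. Such an ideal has non-zero intersection with any subring over which $A$ is finite.

Fix a linear projection $\pr:\mathrm{M}_d(K)\to\fg$. The entries of $(1-\pr)(u-1)$ lie in $\fI^2$, as their differentials vanish on $\fg$. Hence, for sufficiently divisible $\pi\ne0$,
\begin{equation}\label{eq:tangent}
(1-\pr)(u-1)\in\pi^{2n-1}\cO\qquad\text{for all }n\ge1\text{ and }u\in F(\pi^n).
\end{equation}

\subsection{Scalars in the group algebra}

We show here that $\Omega$ contains many elements which act as scalars on the root spaces.

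Let $V$ be a non-trivial composition factor of $\fg$, and let $\Lambda$ be the image of $\Omega$ in $\End_K(V)$. By Zariski density, $\Lambda$ spans $\End_K(V)$, so it is a prime ring. Let $Z\subseteq K$ be the field of fractions of its center. Put $B:=A\cap Z$ and $Q:=Z\Lambda$.

\begin{lemma}\label{lem:conductor}
The ring $A$ is finite over $B$, and $B$ is complete, Noetherian and local. The algebra $Q$ is central simple over $Z$, with $K\otimes_ZQ=\End_K(V)$. Moreover:
\begin{enumerate}[\normalfont(i)]
\item For each non-zero ideal $I$ of $\Lambda$ there is $0\ne b\in B$ with $b(Q\cap A\Lambda)\subseteq I$. In particular, if $y\in Q$, then $ay\in I$ for all sufficiently divisible $a\in B$.
\item The field $Z$ is the field of fractions of the closed subring of $A$ generated by the traces on $V$ of the generic elements.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $n=\dim V$ and $N=n^2$. The Capelli polynomial
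$$c(x;y)=\sum_{s\in\mathrm{Sym}(N)}\operatorname{sgn}(s)\,y_0x_{s(1)}y_1\dotsb x_{s(N)}y_N$$
is multilinear and is not an identity of $\End_K(V)$. So the closed additive span $C$ of its values on $\Lambda$ is a non-zero ideal of $\Lambda$. As $c$ is alternating in the $N$ variables $x_i$, we have
$$c((t-z)x_1,\dotsc,(t-z)x_N;y)=\det(t-z)^n\,c(x;y)\qquad(z\in\Lambda).$$
Comparing coefficients gives $B_0C\subseteq C$, where $B_0$ is the closed subring generated by the coefficients of the polynomials $\det(t-h|_V)^n$, $h\in F$. By Lemma \ref{lem:tight}, the ring $A$ is finite over $B_0$.

Let $L$ be the field of fractions of $B_0$. The algebra $L\Lambda$ is prime and finite-dimensional over $L$, hence simple. If $I\ne0$ is an ideal of $\Lambda$, then $IC\subseteq I$ is a non-zero ideal and a $B_0$-module, so $L\cdot IC=L\Lambda$. Thus every finitely generated $B_0$-submodule of $L\Lambda$ is multiplied into $I$ by a non-zero element of $B_0$. Taking $I=\Lambda$, we see that the center of $L\Lambda$ is $Z$. Hence $L\Lambda=Q$ and $B_0\subseteq B$. This proves the first assertions and (i).

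The traces of elements of $\Lambda$ are reduced traces, so they lie in $B$. By density, they lie in the closed subring in (ii). Choose $\lambda\in\Lambda$ with $\tr\lambda\ne0$. If $z$ is central in $\Lambda$, then $z=\tr(z\lambda)/\tr\lambda$, which proves (ii).
\end{proof}

\begin{proposition}\label{prop:scalars}
Let $0\ne c\in A$. There are a Noetherian subring $A_0$ over which $A$ is finite, an element $0\ne\pi\in A_0\cap cA$, and a subspace $\fh\subseteq\fg$, such that:
\begin{enumerate}[\normalfont(a)]
\item for each $a\in A_0$, some element of $\Omega$ acts on $\fh$ as $\pi a\delta^+$;
\item for all large $n$ and all $u\in F(\pi^n)$, we have $u-1\in\fh+\pi^{n+7}\cO$.
\end{enumerate}
\end{proposition}
\begin{proof}
On any module, $e$ and $\delta^+$ are polynomials in $\delta$ over any subfield of finite index in $K$. This has two consequences. First, on a composition factor, $\delta^+$ lies in the corresponding algebra $Q$. Secondly, (a) holds for all sufficiently divisible $\pi\in A_0$ as soon as the following holds:
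\begin{enumerate}
\item[(a$'$)] for each $a$ in some non-zero ideal of $A_0$, an element of $\Omega$ acts on $\fh$ as $ae$.
\end{enumerate}

We shall use the following observation. Let $V=\fg_1/\fg_2$ be a non-trivial composition factor. Suppose that $\lambda'\in\Omega$ acts on $V$ as $a(\delta^+)^2$, and put $\lambda:=\delta\lambda'\delta$. Then $\lambda\ft=0$ and $\lambda\fg\subseteq\fr$. For each root $\alpha$ which is a weight of $V$, we have
\begin{equation}\label{eq:corner}
\lambda y_\alpha-ay_\alpha\in\fr\cap\fg_2,
\end{equation}
and no weight of $\fr\cap\fg_2$ is a weight of $V$.

Outside the special cases of (F5) we have $\fr\cap\fg_2=0$. So Lemma \ref{lem:conductor}(i) gives (a$'$) with $A_0=B$ and $\fh=\fg$, and (b) follows from \eqref{eq:tangent}. The rest of the proof deals with the special cases, in which $K$ has characteristic $p\in\{2,3\}$.

We use subscripts $s$ and $l$ for the objects attached to $V_s$ and $V_l$. Let $\Phi_s$ and $\Phi_l$ be the sets of short and long roots, and let $\fs$ be the sum of the short root spaces. By (F5), the element $\lambda$ above preserves $\fs$. Hence, when $V=V_s$, it acts on $\ft\oplus\fs$ as $ae$.

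\textit{Step 1: comparing the fields.} For some $i\in\{s,l\}$, the group of linear automorphisms preserving $\Phi_i$ is $W$. One may take $i=s$ for $B_n$, $F_4$ and $G_2$, and $i=l$ for $C_n$ with $n\ge3$. Let $j$ be the other index, and let $q$ be the inseparable degree of $K/Z_i$. We claim that
\begin{equation}\label{eq:fields}
a^q\in Z_i\qquad\text{for all }a\in Z_j.
\end{equation}
Let $h$ be generic and let $\tau\in\Aut(\bar K/Z_i)$. The characteristic polynomial of $h$ on $V_i$ has coefficients in $Z_i$, so $\tau$ permutes the values $\alpha(h)$ for $\alpha\in\Phi_i$. As $\chi\mapsto\chi(h)$ is injective, this permutation is induced by a linear map, hence by some $w\in W$. Since $p\Phi\subseteq\mathbb{Z}\Phi_i$, we get $\tau(\alpha(h))=(w\alpha)(h)$ for all $\alpha\in\Phi$. So $\tau$ fixes the trace of $h$ on $V_j$. This trace therefore lies in the closed subring $\{a\in A\mid a^q\in B_i\}$. Lemma \ref{lem:conductor}(ii) now gives \eqref{eq:fields}.

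\textit{Step 2: comparing the annihilators.} Let $P_s,P_l\subseteq\Omega$ be the annihilators of $V_s$ and $V_l$. Suppose that $P_s\subsetneq P_l$. Apply Lemma \ref{lem:conductor}(i) to the image $I$ of $P_l$ in $\Lambda_s$, obtaining $b$. By \eqref{eq:taylor} and Proposition \ref{prop:min}(iii), there is $1\ne u\in F$ such that $[u]-1$ acts on $V_s$ as an element of $bA\Lambda_s$. This element lies in $b(Q_s\cap A\Lambda_s)\subseteq I$, so $[u]-1\in P_l$. Then $u$ acts trivially on $V_l$, which is impossible as $F$ is torsion-free and $\bG$ is simple. By symmetry, $P_s$ and $P_l$ are either incomparable or equal.

\textit{Step 3: incomparable annihilators.} Each annihilator has non-zero image on the other factor. Let $a\in B_j$ be sufficiently divisible, so that $a^q\in B_s\cap B_l$ by \eqref{eq:fields}. By Lemma \ref{lem:conductor}(i), some $\lambda'\in P_s+P_l$ acts as $a^q(\delta^+)^2$ on both $V_s$ and $V_l$. By \eqref{eq:corner}, the element $\lambda=\delta\lambda'\delta$ acts as $a^q$ on $\fs$ and on $\fr/\fs$. So $\lambda^p$ acts on $\fg$ as $a^{pq}e$.

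This gives (a$'$) with $\fh=\fg$ and $A_0=\{a^{pq}\mid a\in B_j\}$. The ring $B_j$ is finite over $A_0$, since it is complete, Noetherian and local with finite residue field. Again (b) follows from \eqref{eq:tangent}.

\textit{Step 4: equal annihilators.} Take $A_0=B_s$ and $\fh=\ft\oplus\fs$. Then (a$'$) holds by the remark before Step 1. It remains to choose $\pi$ so that (b) holds.

The isomorphism $\Lambda_s\to\Lambda_l$ extends to $Q_s\to Q_l$ and induces an isomorphism $\sigma:Z_s\to Z_l$. By Lemma \ref{lem:conductor}(i) and normality, $B$ is the set of $z\in Z$ such that some non-zero central element of $\Lambda$ multiplies all powers of $z$ into $\Lambda$. Hence $\sigma(B_s)=B_l$, and $\sigma$ is continuous on $B_s$. Extend $\sigma$ to an automorphism of $\bar K$. It preserves $\bar A$. By the Skolem--Noether theorem, there is an $F$-equivariant $\sigma$-semilinear bijection
$$\psi:\bar K\otimes V_s\to\bar K\otimes V_l.$$

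For generic $h$, the map $\sigma$ therefore sends the values $\alpha(h)$, $\alpha\in\Phi_s$, onto the values $\beta(h)$, $\beta\in\Phi_l$. In particular $|\Phi_s|=|\Phi_l|$. So $\Phi$ is $B_2$, $F_4$ or $G_2$, and we may take $i=s$ in Step 1. As $\Phi_s$ spans $\mathbb{Z}\Phi$, there is a linear map $S$ with $S\Phi_s=\Phi_l$ and $\sigma(\chi(h))=(S\chi)(h)$ for $\chi\in\mathbb{Z}\Phi$.

These three root systems admit a linear map sending $\Phi_s$ to $\Phi_l$ and $\Phi_l$ to $p\Phi_s$. The map $S$ differs from it by an automorphism of $\Phi_s$, i.e. by an element of $W$. Thus $S^2\Phi_s=p\Phi_s$, and $\sigma^2$ raises the trace of $h$ on $V_s$ to the $p$th power. By \eqref{eq:fields}, the map $b\mapsto\sigma(\sigma(b)^q)=\sigma^2(b)^q$ is continuous on $B_s$. So Lemma \ref{lem:conductor}(ii) gives $\sigma^2(b)=b^p$ for all $b\in B_s$. For sufficiently divisible $0\ne b\in B_s$, we set
$$\pi:=(b^3\sigma(b)^2)^q\in bB_s.$$
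Then $\sigma(\pi)=(\sigma(b)^3b^{2p})^q$, and so
\begin{equation}\label{eq:expand}
\sigma(\pi)^3\in\pi^4A.
\end{equation}

For $\alpha\in\Phi$ and $u\in\bG$, let $m_\alpha(u)$ be the coefficient of $y_\alpha$ in $\Ad(u)y_{-\alpha}$, and let $c_\alpha(u)$ be the coefficient of $y_\alpha$ in $\pr(u-1)$. As $2\alpha$ is not a root, $m_\alpha\in\fI^2$.

Let $\beta$ be long. The class of $m_\beta$ in $\fI^2/\fI^3=\mathrm{Sym}^2\fg^*$ has the same weight as $c_\beta^2$. This weight space is one-dimensional, because $2\beta$ is a sum of two weights of $\fg$ only as $\beta+\beta$. The class is non-zero, since $m_\beta$ restricts to a non-zero multiple of $t^2$ on the root subgroup of $\beta$. So $c_\beta^2$ is a scalar multiple of $m_\beta$ modulo $\fI^3$.

Write $\beta=S\alpha$, where $S$ is the map attached to $g$. The functions $m_\alpha$ and $m_\beta$ are matrix coefficients of $V_s$ and $V_l$, and $\psi$ matches the eigenspaces of $g$. Hence $m_\beta(u)$ is a fixed multiple of $\sigma(m_\alpha(u))$ for $u\in F$. By \eqref{eq:taylor}, there is $0\ne c'\in A$, independent of $\pi$, such that
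$$c'c_\beta(u)^2\in\sigma(\pi)^{2n}\bar A+\pi^{3n}\bar A\qquad(u\in F(\pi^n)).$$
By \eqref{eq:expand}, the right-hand side lies in $\pi^{4\lfloor2n/3\rfloor}\bar A$. We may assume that $c'$ divides $\pi$ and that $\pi y_\beta\in\cO$. As $A$ is normal, we obtain $c_\beta(u)\in\pi^{n+8}A$ for large $n$, and so $c_\beta(u)y_\beta\in\pi^{n+7}\cO$. Together with \eqref{eq:tangent}, this proves (b).
\end{proof}

\subsection{Approximating centralizers}

We now choose the element $c$ in Proposition \ref{prop:scalars}, which needs two preparations.

First, let $\mu\in A$ be an eigenvalue of $g$ which is not a root of unity. The compact group $\fm$ is the union of the primes of height one. As $\dim A\ge2$, these are closed subgroups of infinite index, so there are uncountably many of them by Baire's theorem. Hence some such prime $\fp$ contains none of the elements $\mu^{p^j}-1$. Every non-trivial closed subgroup of $C_F(g)\cong\Zp$ contains some $g^{p^j}$. Therefore
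\begin{equation}\label{eq:cent}
C_F(g)\cap F(\pi)=1\qquad\text{for all }0\ne\pi\in\fp.
\end{equation}

Secondly, $\fr$ contains no non-zero $\bG$-submodule. Such a submodule would contain some $y_\alpha$. Applying the root subgroup of $-\alpha$ produces a vector with $\ft$-component $d\alpha^\vee(1)$, which is non-zero because $\bG$ is simply connected. By Zariski density, there are $h_1,\dotsc,h_k\in F$ such that the linear map
$$\Psi(x):=\big((1-\pr)x,\ (1-e)(h_1xh_1^{-1}),\dotsc,(1-e)(h_kxh_k^{-1})\big)$$
is injective on $\mathrm{M}_d(K)$.

Choose $0\ne c\in\fp$ so that $ce$ and $c\delta^+$ preserve $\cO$, so that $\Psi(x)\in\cO^{k+1}$ implies $cx\in\cO$, and so that \eqref{eq:tangent} holds for the multiples of $c$. Let $A_0$, $\pi$ and $\fh$ be given by Proposition \ref{prop:scalars}, and write $G_n:=F(\pi^n)$. Below, congruences modulo $\pi^j$ are congruences modulo $\pi^j\cO$. Thus $\Omega$ preserves them, while $e$ and $\delta^+$ lose at most one power of $\pi$. Note also that $e(1)=\delta^+(1)=0$.

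\begin{lemma}\label{lem:divide}
For all large $n$ and all $w\in G_n$, there is $v\in F$ with $v-1\equiv\delta^+(w)\pmod{\pi^{n+3}}$.
\end{lemma}
\begin{proof}
The map $u\mapsto u-1$ is a continuous $F$-equivariant homomorphism $G_n\to\pi^n\cO/\pi^{2n}\cO$. Its image is therefore an $\Omega$-submodule. Let $n$ be large, $u\in G_n$ and $a\in A_0$. Apply to $u-1$ the element $\lambda$ of Proposition \ref{prop:scalars}(a), and also $\delta\lambda$. By Proposition \ref{prop:scalars}(b), we obtain $v,v'\in G_n$ with
\begin{equation}\label{eq:star}
v-1\equiv\pi a\delta^+(u),\qquad v'-1\equiv\pi ae(u)\pmod{\pi^{n+7}}.
\end{equation}

Let $Y_n:=\{u\in G_n\mid e(u)\in\pi^n\cO\}$, which contains $G_{n+1}$. Consider the $A_0$-submodules
$$E_n:=\pi^5\cO+\sum_{u\in Y_n}A_0\,\pi^{-n}e(u)\subseteq\cO.$$
If $u\in Y_n$ and $a=1$, then the element $v'$ in \eqref{eq:star} lies in $Y_{n+1}$ and satisfies $\pi^{-n-1}e(v')\equiv\pi^{-n}e(u)\pmod{\pi^5}$. So $E_n\subseteq E_{n+1}$ for large $n$. Since $\cO$ is a Noetherian $A_0$-module, this chain stabilizes.

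Now let $n$ be large and $w\in G_n\subseteq Y_{n-1}$. As $E_{n-1}=E_{n-2}$, there are $a_i\in A_0$ and $u_i\in Y_{n-2}$ with
$$e(w)\equiv\sum_i\pi a_ie(u_i)\pmod{\pi^{n+4}}.$$
Applying $\delta^+$ gives $\delta^+(w)\equiv\sum_i\pi a_i\delta^+(u_i)\pmod{\pi^{n+3}}$. By \eqref{eq:star}, there are $v_i\in G_{n-2}$ with $v_i-1\equiv\pi a_i\delta^+(u_i)\pmod{\pi^{n+5}}$. Their product $v$ satisfies $v-1\equiv\sum_i(v_i-1)\pmod{\pi^{2n-4}}$, so it is the required element.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
We first describe one approximation step. Let $n$ be large, and let $u\in G_4$ satisfy $\delta(u)\in\pi^n\cO$. The commutator
$$w:=u^{-1}gug^{-1}=1+u^{-1}\delta(u)$$
lies in $G_n$, and $w-1\equiv\delta(u)\pmod{\pi^{n+4}}$. So $\delta^+(w)\equiv e(u)\pmod{\pi^{n+3}}$. Lemma \ref{lem:divide} gives $v\in F$ with $v-1\equiv e(u)\pmod{\pi^{n+3}}$. As $e(u)=\delta^+\delta(u)\in\pi^{n-1}\cO$, we have $v\in G_{n-1}$. The element $u':=uv^{-1}\in G_4$ equals $u-u'(v-1)$. Therefore
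$$u'\equiv u-e(u)\pmod{\pi^{n+3}},\qquad u'\equiv u\pmod{\pi^{n-1}},\qquad\delta(u')\in\pi^{n+3}\cO.$$

Start with any $u\in G_n$, and repeat this step with $n,n+3,n+6,\dotsc$. The resulting sequence converges in the compact group $G_4$. Its limit commutes with $g$ and is congruent to $u-e(u)$ modulo $\pi^{n+2}$. By \eqref{eq:cent}, the limit is $1$. Hence
$$(1-e)(u-1)\in\pi^{n+2}\cO\qquad\text{for all }u\in G_n.$$
Apply this to the conjugates $h_iuh_i^{-1}$ and use \eqref{eq:tangent}. We get $\Psi(u-1)\in\pi^{n+2}\cO^{k+1}$, and so $u\in G_{n+1}$. Thus $G_n=G_{n+1}$ for all large $n$. Since $\bigcap_nG_n=1$, some $G_n$ is trivial. This contradicts Proposition \ref{prop:min}(iii).
\end{proof}

\subsection{Linear groups}

It remains to assemble the results. The passage from non-linearity to an identity, by means of generic matrices, is due to Zubkov \cite{Zub}.

\begin{proof}[Proof of Theorem \ref{thm:C}]
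Let $F$ be free pro-$p$ on $x$ and $y$. The ring $\Zp[[x_{ij},y_{ij}]]$, with $1\le i,j\le d$, is admissible. By Theorem \ref{thm:bounded}, the representation $x\mapsto1+(x_{ij})$, $y\mapsto1+(y_{ij})$ kills some $w_0\ne1$. By specialization, $w_0$ is an identity of $1+\mathrm{M}_d(\mathfrak{n})$ for every finite local commutative ring with maximal ideal $\mathfrak{n}$ and residue characteristic $p$.

Choose non-commuting elements $a,b$ in the $d$th derived subgroup of $F$. By (F1), they form a basis of the closed subgroup they generate. So $w:=w_0(a,b)\ne1$.

Let $S$ be a finite local commutative ring with maximal ideal $\mathfrak{n}$, and let $P\le\GL_d(S)$ be a $p$-group. Its image in $\GL_d(S/\mathfrak{n})$ is either unipotent, or monomial over the algebraic closure, so it has derived length at most $d$. Hence the $d$th derived subgroup of $P$ lies in $1+\mathrm{M}_d(\mathfrak{n})$, and it is trivial if $p\notin\mathfrak{n}$. In both cases $P$ satisfies $w$. The same then holds over every finite commutative ring, as this is a product of local ones.

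Finally, let $P$ be a pro-$p$ group embedded abstractly in $\GL_d(R)$, with $R$ residually finite. Let $\phi:F\to P$ be continuous. For each ideal $I$ of finite index, the composite $F\to\GL_d(R/I)$ is continuous by (F2), so it kills $w$. These ideals intersect trivially, and hence $\phi(w)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Theorem \ref{thm:C}, for every prime $p$ the Sylow pro-$p$ subgroups of $G$ satisfy a pro-$p$ identity depending only on $p$ and $d$. Both statements follow from Corollary \ref{cor:sylow}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Free groups are residually $p$, so a law is a pro-$p$ identity for every $p$. Thus (i) follows from Corollary \ref{cor:sylow}. In (ii), the kernel of the representation is closed and normal, and it is non-trivial by Theorem \ref{thm:A}. It is therefore open.
\end{proof}

\end{document}
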